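\documentclass[10pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbT}{\mathbb T}
\newcommand{\SST}{\mathsf{SST}}
\newcommand{\El}{\mathsf{El}}
\newcommand{\tp}{\;\mathsf{sort}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\sem}[1]{[\![#1]\!]}
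\newcommand{\rprod}{{\textstyle\prod^{\infty}}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\title{Semisimplicial types are undefinable\\ even with excluded middle and dependent choice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that semisimplicial types cannot be defined in homotopy type theory, even after adding the law of excluded middle, dependent choice and Whitehead's principle. Likewise, no type classifies simplicial types or $(\infty,1)$-categories in all $\infty$-toposes satisfying these axioms. It follows that the family-valued semantics of generalized algebraic theories in a univalent universe cannot be carried out inside the type theory.

The countermodels come from Boolean $\infty$-toposes whose $0$-truncated objects are ordinary sets. For each $k$ we construct one whose identity functor has an automorphism that is trivial on the homotopy $k$-category, but non-trivial on a semisimplicial object.
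\end{abstract}

\tableofcontents

\section{Introduction}

A model of one of Cartmell's generalized algebraic theories (gats) assigns to each dependent sort a family, that is, a function into a universe \cite{Car86}. Almeida \cite{Alm26} compares such family-valued models with diagrammatic ones, and shows in particular that the two notions agree when there are no sort equality axioms. In homotopy type theory (HoTT) the universe is univalent, and the analogous comparison becomes a way of describing homotopy coherent structures.

For example, let $\mathbb S_n$ be the gat with sort axioms
\begin{align*}
&\vdash X_0\tp\\
x,y:X_0&\vdash X_1(x,y)\tp\\
x,y,z:X_0,\ f:X_1(x,y),\ g:X_1(y,z),\ h:X_1(x,z)&\vdash X_2(x,y,z,f,g,h)\tp
\end{align*}
and so on, up to a sort $X_n$ depending on the boundary of an $n$-simplex. Its family-valued models in the first universe $U_0$ form a closed type
\[
\SST_n=\sum_{X_0:U_0}\ \sum_{X_1:X_0\to X_0\to U_0}\cdots .
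\]
This type classifies homotopy coherent semisimplicial objects with simplices up to dimension $n$. However, it is written down by a recursion that takes place outside the type theory. The \emph{problem of semisimplicial types}, raised by Voevodsky and others at the Institute for Advanced Study in 2012--13, asks for a single term $F:\bbN\to U_1$ with $F(n)\simeq\SST_n$ for every numeral $n$ (see \cite{Kra18} for this formulation).

This problem stands in the way of defining $(\infty,1)$-categories in HoTT \cite{CapKra18} and of interpreting HoTT in itself \cite{Kra21}. It has solutions in extensions of the theory, such as two-level type theory \cite{ACKS23} and displayed type theory \cite{KolShu23}, and a recent preprint gives a definition using one additional axiom \cite{Cay26}. For the system of the HoTT book it has remained open \cite{Alt26}.

We answer it negatively, and we show that classical logic does not help. The second point is a real constraint on the proof. Under excluded middle, types satisfy the Cantor--Schr\"oder--Bernstein theorem \cite{Esc21}, which produces equivalences that respect no structure. Moreover, the usual presheaf and gluing models are not available as countermodels, since they are not Boolean. We consider the following axioms, for all universes:
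\begin{itemize}[noitemsep]
\item[(LEM)] every proposition is true or false;
\item[(DC)] for every tower of surjections $\cdots\to A_1\to A_0$ between arbitrary types, $\lim A_r\to A_0$ is surjective;
\item[(WP)] every $\infty$-connected map is an equivalence (Whitehead's principle).
\end{itemize}

\begin{theorem}\label{th:main}
In HoTT with LEM, DC and WP, there is no closed term $F:\bbN\to U_j$, for any $j$, such that the type $F(n)\simeq\SST_n$ has a closed term for every numeral $n$.
\end{theorem}

No structure on $F$ is assumed, and the equivalences are not required to be uniform in $n$. Since a code for $\mathbb S_n$ is a primitive recursive function of $n$, it follows that no term sends the code of each finite gat with only sort axioms to its type of family-valued models. In particular, the theory has no interpreter for its own types that is correct on every code.

We will deduce this from a semantic statement. Call an $\infty$-topos \emph{classical} if every monomorphism is complemented, every $\infty$-connected map is an equivalence, and the limit of every tower of effective epimorphisms maps to the base of the tower by an effective epimorphism. These properties pass to slices, so the three axioms hold in a classical $\infty$-topos.

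\begin{theorem}\label{th:semantic}
Let $\Gamma$ be a context of HoTT that has a global element in every classical $\infty$-topos.
\begin{enumerate}[label=(\alph*),noitemsep]
\item For every type $F$ in context $\Gamma,\,m:\bbN$, there are a classical $\infty$-topos, a global element $\gamma$ of $\Gamma$ and a numeral $n$ such that $F(\gamma,n)$ is not equivalent to $\SST_n$.
\item For every type $F$ in context $\Gamma$, there are a classical $\infty$-topos and a global element $\gamma$ such that $F(\gamma)$ is not equivalent to the classifier of small semisimplicial objects. The same holds for simplicial objects, and for internal $(\infty,1)$-categories (complete Segal objects).
\end{enumerate}
\end{theorem}

Thus no finite list of further postulates can help, as long as it can be interpreted in all classical $\infty$-toposes. This applies, for instance, to higher inductive types with propositional computation rules. We make no claim about the full axiom of choice.

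The main work is the following construction, where $h_k$ denotes the homotopy $k$-category.

\begin{theorem}\label{th:phantom}
For every $k\ge1$ there are a classical $\infty$-topos $\cE$, whose category of $0$-truncated objects is $\mathrm{Set}$, and a natural automorphism $\eta$ of $\id_{\cE}$ such that:
\begin{enumerate}[label=(\alph*),noitemsep]
\item the induced automorphism of $\id_{h_k\cE}$ is homotopic to the identity;
\item for every sufficiently large $n$, there is an $n$-truncated semisimplicial object $A$ of $\cE$ for which $\eta_A:A\to A$ is not homotopic to the identity. There are also semisimplicial, simplicial and complete Segal objects with this property.
\end{enumerate}
\end{theorem}

The idea is that a single type-theoretic expression involves only a bounded amount of coherence, so it cannot detect $\eta$ when $k$ is large. The automorphism comes from a class in a high derived limit over an uncountable ordinal $\lambda$ \cite{Mit73}, which vanishes on every bounded part of $\lambda$. As in a Fraenkel--Mostowski model, we arrange that every indecomposable object of $\cE$ has bounded support in $\lambda$. The difficulty is that homotopy colimits normally glue objects with different supports into one indecomposable object. We prevent this by using acyclic maps, which are epimorphisms of spaces (see \cite{BJR24}).

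Several ingredients have precedents. Embedding a space in an acyclic one by means of a wreath product is in the spirit of \cite{KanThu76}. Turning approximate equivalences into an actual equivalence of ultraproducts is the method of \cite{BSS20}, and filter products were studied as models of HoTT in \cite{Ras25}. We also need the interpretation of HoTT to be invariant under equivalences of $\infty$-categories. This is closely related to the internal language theorems of \cite{NguUem22,Mar26,Pet26}. We give a direct proof that includes the judgmental rules for inductive types, using gluing \cite{Shu15} and spans of equivalences \cite{KapLum18,TTS21}.

\subsection*{Organization of the text}
\begin{itemize}[noitemsep]
\item In Section \ref{sec:twisting}, we deduce Theorems \ref{th:main} and \ref{th:semantic} from Theorem \ref{th:phantom}.
\item In Section \ref{sec:acyclic}, we realize a derived limit class in a system of acyclic maps.
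\item In Section \ref{sec:topos}, we assemble these maps into a site and prove Theorem \ref{th:phantom}.
\item The appendix, which is independent of the rest, contains the invariance result.
\end{itemize}

\subsection*{Conventions}
\begin{itemize}[noitemsep]
\item We work in ZFC with a proper class of inaccessible cardinals.
\item HoTT means the formal system of \cite[A.2--A.3]{UFP13}. It has $\Pi$, $\Sigma$, identity types, $0$, $1$, $+$, $\bbN$, the circle, cumulative universes $U_0,U_1,\dots$, function extensionality and univalence. As usual, we identify the syntax with the initial model.
\item We use the language of \cite{Lur09}, and $\cS$ is the $\infty$-category of spaces. Limits of spaces are homotopy limits. The $\infty$-category $h_k\mathcal C$ is obtained from $\mathcal C$ by $(k-1)$-truncating its mapping spaces.
\item An \emph{$n$-truncated semisimplicial object} is a contravariant functor on the category of the ordinals $[0],\dots,[n]$ and injective monotone maps. This places no restriction on its values.
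\item We interpret HoTT in $\infty$-toposes as in \cite{Shu19}; see the appendix. The universe $U_i$ classifies the relatively $\theta_i$-compact maps, where $\theta_0<\theta_1<\dots<\theta_\omega$ are inaccessibles that are sufficiently large for the countably many $\infty$-toposes and diagrams under discussion. \emph{Small} refers to $\theta_0$.
\end{itemize}

\section{Twisted $\infty$-toposes and definability}\label{sec:twisting}

Let $\bbT$ stand for one of the four kinds of objects in Theorem \ref{th:phantom}(b). For an $\infty$-topos $\cE$, consider the functor sending $E\in\cE$ to the space of levelwise small $\bbT$-objects in $\cE/E$. By descent it takes colimits to limits, so it is represented by an object $S_\bbT$, the \emph{classifier} of small $\bbT$-objects. In the $n$-truncated semisimplicial case we write $S_n$.

\begin{lemma}\label{lem:sst}
The interpretation of $\SST_n$ is equivalent to $S_n$.
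\end{lemma}

\begin{proof}
We argue by induction on $n$. To extend a small $(n-1)$-truncated semisimplicial object to dimension $n$ is to give a small map into its $n$th matching object. The context of the sort $X_n$ is interpreted as this matching object, computed by attaching one face of $\partial\Delta^n$ at a time, and $U_0$ classifies small maps.
\end{proof}

\begin{construction}\label{con:twist}
An automorphism $\eta$ of $\id_\cE$ determines a pointed map $S^2\to B\Aut(\cE)$, hence a diagram of $\infty$-categories indexed by $S^2$. Let $\cE^\eta$ be its limit, and let $u:\cE^\eta\to\cE$ be evaluation at the base point. For the identity automorphism we obtain $\cE^1=\Fun(S^2,\cE)$.

By \cite[\S6.3.2, \S6.3.5]{Lur09}, $\cE^\eta$ is an $\infty$-topos and $u$ is pullback along an effective epimorphism $E\to1$. Hence $u$ is conservative and preserves limits, colimits, dependent products and the classifiers $S_\bbT$. It also preserves and reflects relative $\theta_i$-compactness. In particular, $\cE^\eta$ is classical if $\cE$ is.
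\end{construction}

\begin{definition}
An object $Y\in\cE^\eta$ is \emph{untwisted} if $\pi_0\Map(1,Y)\to\pi_0\Map(1,uY)$ is surjective.
\end{definition}

\begin{lemma}\label{lem:untwisted}
The classifier $S_\bbT\in\cE^\eta$ is untwisted if and only if $\eta_A\simeq\id_A$ for every small $\bbT$-object $A$ of $\cE$.
\end{lemma}

\begin{proof}
The space of small $\bbT$-objects of $\cE^\eta$ is the space of sections of a fibration over $S^2$, whose fiber is the space of small $\bbT$-objects of $\cE$. A point $A$ of the fiber extends to a section precisely when the boundary map $\pi_2(S^2)\to\pi_0\Aut(A)$ vanishes. This map sends a generator to $\eta_A$.
\end{proof}

\begin{construction}
The \emph{reduced product} of a sequence of $\infty$-categories is
\[
\rprod\mathcal C_k=\colim_m\prod_{k\ge m}\mathcal C_k .
\]
It commutes with finite limits of $\infty$-categories, since products and filtered colimits do. The homotopy groups of its mapping spaces are the reduced products of those of the factors. Therefore the natural functor
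\[
\rprod\mathcal C_k\longrightarrow\rprod h_k\mathcal C_k\tag{$*$}
\]
is an equivalence.
\end{construction}

\begin{proof}[Proof of Theorem \ref{th:semantic}, assuming Theorem \ref{th:phantom}]
Choose $(\cE_k,\eta_k)$ as in Theorem \ref{th:phantom} for every $k$. By part (a) of that theorem and $(*)$, the $S^2$-indexed diagram with value $\rprod\cE_k$ determined by the $\eta_k$ is constant. Taking limits, we obtain an equivalence
\[
H:\rprod\cE_k^{\eta_k}\longrightarrow\rprod\cE_k^1
\]
that commutes with the functors $u$ to $\rprod\cE_k$.

Both sides are models of HoTT, with the interpretation computed factorwise (Remark \ref{rem:models}). On either side, a map is classified by $U_i$ if and only if its image under $u$ is relatively $\theta_i$-compact in almost all factors. So $H$ preserves and reflects this property. A univalent map is determined up to equivalence by the class of its pullbacks \cite{GepKoc17}. Thus $H$ preserves the universes, and by Proposition \ref{prop:invariance} it commutes with the interpretations up to natural equivalence.

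Suppose that $F$ is a counterexample to (a). Choose a global element $\gamma_k$ of $\Gamma$ in $\cE_k^{\eta_k}$ and a number $n_k$ as in Theorem \ref{th:phantom}(b). The sequence $(\gamma_k,n_k)_k$ is a global element of $\Gamma\times\bbN$, and $H$ carries it to another one, say $(\gamma'_k,n'_k)_k$. Each $n'_k$ is a numeral, because the terminal object of $\cE_k^1$ has no non-trivial subobjects. Using Lemma \ref{lem:sst}, we get
\[
H\big((S_{n_k})_k\big)\simeq H\big((F(\gamma_k,n_k))_k\big)\simeq(F(\gamma'_k,n'_k))_k\simeq(S_{n'_k})_k .
\]
By Lemma \ref{lem:untwisted}, every $S_{n'_k}\in\cE^1_k$ is untwisted, so every global element of $u((S_{n'_k})_k)$ lifts along $u$. By the same lemma, each $uS_{n_k}$ has a global element that does not lift to $\cE_k^{\eta_k}$. The sequence of these elements does not lift in the reduced product. This is impossible, since $H$ commutes with $u$.

The proof of (b) is the same, with $S_\bbT$ in place of $S_{n_k}$ and $S_{n'_k}$.
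\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Such a term $F$ would use finitely many instances of LEM, DC and WP. These form a context $\Gamma$ that is contractible in every classical $\infty$-topos. The equivalences $F(n)\simeq\SST_n$ could be interpreted in every classical $\infty$-topos, whichever instances of the axioms they use. This contradicts Theorem \ref{th:semantic}(a).
\end{proof}

\section{A system of acyclic maps}\label{sec:acyclic}

In this section and the next, we fix $k\ge1$ and a regular cardinal $\lambda>\aleph_\omega$. Mitchell \cite{Mit73} proved that a directed set of cofinality at least $\aleph_\omega$ has infinite cohomological dimension over every non-zero ring. So we can choose $N\ge\max(k,2)$ and an inverse system $(M_i)_{i<\lambda}$ of $\bbF_2$-vector spaces with $\lim^NM\ne0$.

\begin{construction}
Let $K$ be the semisimplicial set whose $q$-simplices, for $q\le N$, are the chains $c=(i_0<\dots<i_q)$ in $\lambda$, with no simplices above dimension $N$. Let $K_i\subset K$ consist of the chains with entries $\le i$. Setting $M(c)=M_{\min c}$ defines a coefficient system on $K$.

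A semisimplicial set $L$ over $K$ then has a cochain complex, with $C^q(L)=\prod_{c\in L_q}M(c)$. Place $C^q(L)$ in homological degree $N+1-q$, and let $G(L)$ be the corresponding simplicial vector space. It is connected and $(N+1)$-truncated.

The same cochain complex, formed with chains of all lengths, computes $\lim^*M$. Choose an $N$-cocycle $\alpha$ representing a non-zero class. We regard $\alpha\in C^N(K)$ as a loop in $G(K)$.
\end{construction}

\begin{lemma}\label{lem:alpha}
The loop $\alpha$ is not null-homotopic in $\lim_iG(K_i)$. For each $i$, it lies in the identity component of $\Omega G(K_i)$, and this component is $(N-1)$-connected.
\end{lemma}

\begin{proof}
Restriction of cochains to a subcomplex is surjective. So the system $G(K_i)$ is Reedy fibrant and its limit is $G(K)$. Now $\pi_1G(K)=C^N(K)/dC^{N-1}(K)$, in which $\alpha\ne0$.

The interval $[0,i]$ has a largest element, so the higher derived limits over it vanish. Hence $\alpha|_{K_i}$ is a coboundary, and $\pi_rG(K_i)=0$ for $2\le r\le N$.
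\end{proof}

We now enlarge the spaces $G(L)$ so that the restriction maps become acyclic, without killing $\alpha$. By a \emph{complex} we will mean a disjoint union of subcomplexes of $K$.

\begin{construction}\label{con:W}
Let $L$ be a complex and $T$ a non-empty finite set. A $q$-simplex of the semisimplicial set $L[T]$ is a simplex $c\in L_q$ together with a labelling of all its non-empty faces, including $c$ itself, by elements of $T$. Face maps restrict the labelling. Let $\Sym(T)^L$ be the product of one copy of $\Sym(T)$ for each simplex of $L$. It acts on $L[T]$ over $L$, the copy indexed by $c$ permuting the labels of $c$.

Put $T_m=\prod_{r=1}^m\{1,\dots,r\}$. Using the projections $T_{m+1}\to T_m$ and the inclusions $\Sym(T_m)\to\Sym(T_{m+1})$, define
\[
W(L)=\colim_m\ G(L[T_m])_{h\Sym(T_m)^L},
\]
where the homotopy orbits are given by the standard Borel construction. This is a connected $(N+1)$-truncated Kan complex with a base point $0$. It has the following structure.
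\begin{itemize}[noitemsep]
\item An inclusion $L'\subset L$ induces a pointed Kan fibration $W(L)\to W(L')$, functorially.
\item These maps give isomorphisms $W(L\sqcup L')\cong W(L)\times W(L')$, and $W(\varnothing)$ is a point.
\item Cochains pulled back from $L$ to $L[T_m]$ are invariant under $\Sym(T_m)^L$. So $G(L)$ acts on $W(L)$ by translation, compatibly with restriction.
\end{itemize}
\end{construction}

\begin{proposition}\label{prop:acyclic}
For complexes $L'\subset L$, the fibers of $W(L)\to W(L')$ are acyclic. Consequently this map is an epimorphism in $\cS$.
\end{proposition}

\begin{proof}
Maps with acyclic fibers are closed under composition, and $L$ has dimension at most $N$. So we may assume that $L$ is obtained from $L'$ by adding a set $J$ of $q$-simplices. None of them is a proper face of a simplex of $L$. The fiber over the base point is therefore $\colim_mF_m$, where
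\[
F_m=\prod_{c\in J}\big(Y_{c,m}^{T_m}\big)_{h\Sym(T_m)}.
\]
Here $Y_{c,m}$ is the Eilenberg--Mac Lane space, in degree $N+1-q\ge1$, of the vector space of $M(c)$-valued functions on the $T_m$-labellings of the proper faces of $c$.

The space $F_m$ is rationally acyclic. Indeed, it fibers over the classifying space of the locally finite group $\Sym(T_m)^J$, and the fiber is an Eilenberg--Mac Lane space of a torsion abelian group.

Next fix $m$ and a prime $\ell$, and put $E_r=\prod_{c\in J}(Y_{c,m}^r)_{h\Sigma_r}$. The block sum maps $E_r\times E_{r'}\to E_{r+r'}$ make $R=\bigoplus_rH_*(E_r;\bbF_\ell)$ a graded-commutative ring. For $r=m!$ we have $F_m=E_r$. With $s=m'!/m!$, the map $F_m\to F_{m'}$ factors through the power map
\[
E_r\xrightarrow{\text{diagonal}}E_r^s\longrightarrow E_{rs}.
\]
The degree-preserving linear maps $H_*(E_r;\bbF_\ell)\to R$ form a commutative $\bbF_\ell$-algebra under convolution. The power map induces $\iota^{*s}$, where $\iota$ is the inclusion. Write $\iota=\iota_0+\iota_+$, with $\iota_0$ concentrated in degree zero and $\iota_+$ in positive degrees. Then
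\[
\iota^{*\ell^a}=\iota_0^{*\ell^a}+\iota_+^{*\ell^a}
\]
vanishes in degrees $0<d<\ell^a$, and so do its convolution powers. For large $m'$, the number $s$ is divisible by $\ell^a$. Thus $\colim_mF_m$ has trivial reduced homology over every prime field, and it is acyclic.

The suspension of an acyclic space is contractible. So the codiagonal of a map with acyclic fibers is an equivalence, which means that the map is an epimorphism.
\end{proof}

\begin{proposition}\label{prop:survives}
The loop $t\mapsto\alpha(t)\cdot0$ in $\lim_iW(K_i)$ is not null-homotopic.
\end{proposition}

\begin{proof}
Put $\widetilde W_i=\colim_mG(K_i[T_m])$. We have fiber sequences
\[
\widetilde W_i\longrightarrow W(K_i)\longrightarrow B\big(\colim_m\Sym(T_m)^{K_i}\big),
\]
natural in $i$. The limit of the bases is $1$-truncated, so $\pi_1\lim_i\widetilde W_i\to\pi_1\lim_iW(K_i)$ is injective. Our loop is the image of $\alpha$ under the maps $G(K_i)\to\widetilde W_i$. Labelling every face by $(1,\dots,1)$ gives compatible sections $K_i\to K_i[T_m]$, hence retractions $\widetilde W_i\to G(K_i)$ that are natural in $i$. We conclude by Lemma \ref{lem:alpha}.
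\end{proof}

\section{A Boolean $\infty$-topos with a phantom automorphism}\label{sec:topos}

We will now prove Theorem \ref{th:phantom}. Let $\kappa=\lambda^+$, and let $P=\kappa\times\lambda$ with the product order. The second coordinate measures supports. The first one indexes independent copies of the spaces $W(K_i)$, and it is there to keep $\alpha$ alive after sheafification.

\subsection{The site and its sheaves}

\begin{construction}\label{con:site}
Let $\cA$ be the simplicial category with set of objects $P$ and
\[
\cA\big((\mu,i),(\nu,j)\big)=
\begin{cases}
W\big([\mu,\nu)\times K_i\big)&\text{if }\mu\le\nu\text{ and }i\le j,\\
\varnothing&\text{otherwise.}
\end{cases}
\]
Here $[\mu,\nu)\times K_i$ is a disjoint union of copies of $K_i$. Composition restricts the second factor from $K_j$ to $K_i$:
\[
W([\mu,\nu)\times K_i)\times W([\nu,\xi)\times K_j)\longrightarrow W([\mu,\nu)\times K_i)\times W([\nu,\xi)\times K_i)\cong W([\mu,\xi)\times K_i).
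\]
We regard $\cA$ as an $\infty$-category. Its non-empty mapping spaces are connected, so its homotopy category is the directed poset $P$. The base points define a functor $b:P\to\cA$.

Write $y(p)=\cA(p,-)$. Since $P$ is directed, the non-empty subfunctors of the $y(p)$ are the covering sieves of a Grothendieck topology on $\cA^\op$. Let $\cF\subset\Fun(\cA,\cS)$ be the $\infty$-topos of sheaves, and let $\cE\subset\cF$ be its hypercompletion.
\end{construction}

For $Y:\cA\to\cS$, put $c(Y)=\colim_{p\in P}\pi_0Y(p)$. An \emph{atom} is a sheaf $Y$ for which $c(Y)$ is a singleton. We write $\At\subset\cF$ for the full subcategory of atoms.

\begin{lemma}\label{lem:atoms}
The $\infty$-category $\cF$ is the free coproduct completion of $\At$. If $Y$ is an atom, the inclusion of any non-empty subfunctor $Y'\subset Y$ becomes an equivalence after sheafification.
\end{lemma}

\begin{proof}
Every functor $Y$ is a coproduct, indexed by $c(Y)$, of functors $Y_a$ with $c(Y_a)=*$. If $c(R)=*$, then $\Map(R,-)$ preserves coproducts. This applies to the $y(p)$ and their covering sieves, so a coproduct of functors is a sheaf if and only if all its summands are. It also applies to atoms, and the first claim follows.

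For the second claim, any element of $Y$ and any element of $Y'$ have a common image in some $\pi_0Y(p)$. This image lies in $Y'$. So the monomorphism $Y'\to Y$ is locally surjective.
\end{proof}

\begin{proposition}\label{prop:classical}
The $\infty$-topos $\cE$ is classical, and its category of $0$-truncated objects is $\mathrm{Set}$.
\end{proposition}

\begin{proof}
It is hypercomplete by construction. Limits, subobjects, effective epimorphisms and $0$-truncated objects in $\cE$ are the same as in $\cF$, so we can check the other claims in $\cF$.

By Lemma \ref{lem:atoms}, a subobject of a sheaf is a union of its atomic summands, and so it is complemented. A sheaf of sets factors through $P$, and the sheaf condition says that all its transition maps are bijections. Such a sheaf is constant.

Finally, let $\cdots\to Y_1\to Y_0$ be a tower of effective epimorphisms, and let $a_0\in Y_0(p_0)$. By local surjectivity, choose recursively morphisms $f_r:p_r\to p_{r+1}$ and elements $a_{r+1}\in Y_{r+1}(p_{r+1})$ lifting $f_ra_r$. The $p_r$ have an upper bound $p$. Choose any morphisms $g_r:p_r\to p$. Since the mapping spaces are connected, there are paths $g_{r+1}f_r\simeq g_r$. The elements $g_ra_r$ thus define a point of $\lim_rY_r(p)$ lifting $g_0a_0$.
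\end{proof}

\begin{remark}
The last argument also shows that a product of fewer than $\lambda$ effective epimorphisms is an effective epimorphism, in every slice. Since $\lambda$ can be arbitrarily large, Theorem \ref{th:main} remains true if we add, for example, choice for all families indexed by $2^{\bbN}$.
\end{remark}

\subsection{Atoms have bounded support}

Let $\cA_i\subset\cA$ be the full subcategory of the objects $(\mu,j)$ with $j\le i$. Let $\At_i$ consist of the atoms whose restriction to $\cA_i$ is non-empty. Then $\At$ is the increasing union of the $\At_i$.

\begin{proposition}\label{prop:support}
The restriction functor $\At_i\to\Fun(\cA_i,\cS)$ is fully faithful.
\end{proposition}

\begin{proof}
For $i\le j$ there is a unique morphism $(\mu,i)\to(\mu,j)$. The image of the induced map $y(\mu,j)\to y(\mu,i)$ is a covering sieve $R$. At every object where $R$ is non-empty, $y(\mu,j)\to R$ has the form
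\[
W([\mu,\nu)\times K_j)\longrightarrow W([\mu,\nu)\times K_i).
\]
By Proposition \ref{prop:acyclic}, it is an epimorphism in $\Fun(\cA,\cS)$. So for every sheaf $Y$, the map $Y(\mu,i)\simeq\Map(R,Y)\to Y(\mu,j)$ is a monomorphism.

The inclusion $\cA_i\to\cA$ has the right adjoint $(\mu,j)\mapsto(\mu,\min(i,j))$. Hence the left Kan extension of $Y|_{\cA_i}$ is given by $Y^i(\mu,j)=Y(\mu,\min(i,j))$, and we have just seen that the counit $Y^i\to Y$ is a monomorphism. If $Y\in\At_i$, then $Y^i$ is non-empty. For every sheaf $Y'$, Lemma \ref{lem:atoms} now gives
\[
\Map(Y,Y')\simeq\Map(Y^i,Y')\simeq\Map(Y|_{\cA_i},Y'|_{\cA_i}).\qedhere
\]
\end{proof}

\begin{construction}
The simplicial group $G(K)$ acts on $W([\mu,\nu)\times K_i)$ through $G(K)\to G(K_i)\to G([\mu,\nu)\times K_i)$. These actions are compatible with composition, so $G(K)$ acts on $\cA$, fixing the objects. Its action on $\cA_i$ factors through $G(K_i)$, compatibly as $i$ varies.

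The loop $\alpha$ therefore gives a loop in $\Aut(\cA)$, that is, an automorphism of $\id_\cA$. Whiskering gives an automorphism $\eta$ of the identity functor of $\Fun(\cA,\cS)$. It restricts to the full subcategories $\cF$ and $\cE$.
\end{construction}

\begin{proposition}\label{prop:trivial}
The automorphism induced by $\eta$ on $\id_{h_k\cE}$ is homotopic to the identity.
\end{proposition}

\begin{proof}
Let $Q_i$ be the automorphism space of the inclusion $\At_i\to\cF$, or equivalently of the evaluation functor $\At_i\times\cA\to\cS$. Let $Q'_i$ be that of the evaluation functor $\At_i\times\cA_i\to\cS$. Both are inverse systems in $i$. By Proposition \ref{prop:support}, the natural restriction map $Q_i\to Q'_i$ is an equivalence. The action of $G(K_i)$ on $\cA_i$ gives maps
\[
\Omega G(K_i)\longrightarrow Q'_i\simeq Q_i\longrightarrow\Aut(\At_i\to h_k\cF),
\]
natural in $i$, under which $\alpha$ goes to $\eta$ and $0$ goes to the identity.

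The last space is $(k-1)$-truncated. By Lemma \ref{lem:alpha}, $\alpha$ and $0$ both lie in the identity component of $\Omega G(K_i)$, whose $(k-1)$-truncation is contractible. So on these components, the map of inverse systems factors through the terminal system. It follows that $\eta$ and the identity are homotopic in
\[
\lim_i\Aut(\At_i\to h_k\cF)\simeq\Aut(\At\to h_k\cF)\simeq\Aut(h_k\At\to h_k\cF).
\]

Truncation of spaces commutes with products and coproducts. So by Lemma \ref{lem:atoms}, $h_k\cF$ is the free coproduct completion of $h_k\At$, and its identity functor is left Kan extended from $h_k\At$. The space above is therefore $\Aut(\id_{h_k\cF})$. We conclude by restricting to the full subcategory $h_k\cE$.
\end{proof}

\subsection{A diagram that detects the automorphism}

\begin{construction}
Let $\hat y:\cA^\op\to\cE$ be the hypersheafified Yoneda embedding. Let $B$ be the nerve of $P$ of the kind $\bbT$. That is, we use weakly increasing chains in the simplicial and complete Segal cases, strictly increasing chains in the semisimplicial case, and strictly increasing chains of dimension at most $n$ in the $n$-truncated case. Define
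\[
A_q=\coprod_{(p_0,\dots,p_q)\in B_q}\hat y(p_q),
\]
with structure maps induced by $b:P\to\cA$. This is a $\bbT$-object of $\cE$. In the simplicial version it is the right fibration over the poset $P$ classified by $\hat y\circ b^\op$, so it is a complete Segal object.
\end{construction}

\begin{proposition}\label{prop:nontrivial}
The automorphism $\eta_A$ is not homotopic to the identity, provided that $n\ge N+2$ in the $n$-truncated case.
\end{proposition}

\begin{proof}
Replacing $b$ by $\alpha(t)\circ b$ gives a family $(A_t)_{t\in S^1}$ of $\bbT$-objects over $B$. Since $\hat y$ is equivariant, the monodromy of this family is $\eta_A^{\pm1}$. Suppose that it is trivial.

The functor $x^*Y=\colim_P(Y\circ b)$ on $\Fun(\cA,\cS)$ preserves colimits and finite limits, and it inverts the inclusions of covering sieves. As $\cS$ is hypercomplete, it factors through $\cE$. Thus $x^*A_t$ is obtained by the same construction from the diagram $Z_t:P^\op\to\cS$ with
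\[
Z_t(\mu,i)=\colim_{\nu<\kappa}W([\mu,\nu)\times K_i).
\]
The maps in this colimit append base points. The spaces $Z_t(\mu,i)$ and the restriction maps in $i$ do not depend on $t$. The map $Z_t(\mu',i)\to Z_t(\mu,i)$ inserts $\alpha(t)\cdot0$ in the coordinates belonging to $[\mu,\mu')$.

We claim that the space of sections of $x^*A_t\to B$ is $\lim Z_t$. In the untruncated cases, this is the usual formula for a homotopy limit. In the truncated case, the space of sections is the limit of $Z_t(\max c)$ over the poset of simplices $c$ of $B$. Equivalently it is $\Map(D,Z_t)$, where $D(p)$ is the classifying space of $\{c\mid\max c\ge p\}$. The operation $c\mapsto c\cap P_{\ge p}$ deforms $D(p)$ onto the $n$-skeleton of the nerve of $P_{\ge p}$, so $D(p)$ is $(n-1)$-connected. As $Z_t$ is $(N+1)$-truncated and $n\ge N+2$, the claim follows.

At the base point of $S^1$, the elements $0$ give a section $B\to x^*A$. By triviality of the family, it extends to a family of maps $B\to x^*A_t$. All of these are sections, since $\Map(B,B)$ is discrete and $S^1$ is connected. So we have a point of $\lim Z_t$ depending on $t\in S^1$. In particular, we have loops
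\[
z_\mu:S^1\longrightarrow\lim_{i<\lambda}\ \colim_{\nu<\kappa}W([\mu,\nu)\times K_i)\qquad(\mu<\kappa)
\]
such that $z_0$ is homotopic to $z_\mu$ with $\alpha\cdot0$ inserted in the coordinates below $\mu$. Taking $\mu=\nu+1$, we see that for every $\nu<\kappa$, the $\nu$th coordinate of $z_0$ is homotopic to the loop $\alpha\cdot0$ in $\lim_iW(K_i)$.

On the other hand, $\kappa$ is regular and larger than $\lambda$, so the colimit over $\kappa$ commutes with the limit over $\lambda$. Hence $z_0$ factors through $\lim_iW([0,\nu)\times K_i)$ for some $\nu<\kappa$. Its $\nu$th coordinate is then null-homotopic, which contradicts Proposition \ref{prop:survives}.
\end{proof}

Theorem \ref{th:phantom} is the conjunction of Propositions \ref{prop:classical}, \ref{prop:trivial} and \ref{prop:nontrivial}.

\appendix

\section{Invariance of the interpretation under equivalences}

\begin{definition}
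A \emph{simplicial model} consists of the following.
\begin{itemize}[noitemsep]
\item A $\pi$-tribe $\cM$ \cite{Joy17} enriched in Kan complexes. We require that its terminal object, pullbacks of fibrations and dependent products be enriched, that representable functors send fibrations to Kan fibrations, and that its homotopy equivalences be the simplicial ones.
\item A univalent fibration $\El\to U_\omega$ carrying the type formers of HoTT, in the sense of \cite[\S1.4]{KapLum21}.
\item Enriched subobjects $U_0\subset U_1\subset\dots\subset U_\omega$ that are univalent and closed under the type formers, with a code for $U_i$ in $U_{i+1}$.
\end{itemize}
Types are interpreted as maps to $U_\omega$. Each rule is implemented by one morphism out of the \emph{generic context} $\Theta$ of its premises; for the formation of $A+B$, for example, $\Theta=U_\omega\times U_\omega$. We write $\Theta^i\subset\Theta$ for the part where the type parameters lie in $U_i$.
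\end{definition}

\begin{remark}\label{rem:models}
By \cite{Shu19}, every $\infty$-topos is presented by a type-theoretic model topos. This has univalent universes for the relatively $\theta_i$-compact maps, closed under our type formers, and its fibrant objects form a simplicial model.

Strict cumulativity comes from the \emph{realignment} property of these universes: a classifying map given over a subobject extends to the whole base (see also \cite{GSS22}). Indeed, suppose that a fibration over $\Theta$ has the size allowed by $U_i$ over each $\Theta^i$. Classifying it successively over $\Theta^0,\Theta^1,\dots$ and then over $\Theta$, we obtain a code that maps each $\Theta^i$ into $U_i$.

All the structure of a simplicial model is inherited by products and by filtered colimits along structure-preserving functors. So a reduced product of simplicial models is a simplicial model, and its $\infty$-category is the reduced product of those of the factors.
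\end{remark}

\begin{proposition}\label{prop:invariance}
Let $\cM_1$, $\cM_2$ be simplicial models. Let $H$ be an equivalence between their $\infty$-categories that preserves the universal fibration over $U_i$, up to equivalence, for every $i\le\omega$. Then $H\circ\sem-_1\simeq\sem-_2$ as functors on the category of contexts of HoTT.
\end{proposition}

\begin{proof}
\textbf{A common ambient category.} Enlarging the set-theoretic universe, regard $\cM_1$ and $\cM_2$ as small. Choose a simplicial category $\mathcal D$ with Dwyer--Kan equivalences to both that are compatible with $H$. Let $\cN$ be the category of simplicial presheaves on $\mathcal D$ with the injective model structure. It is a type-theoretic model topos; in particular it is right proper and its cofibrations are the monomorphisms.

For $e=1,2$, let $y_e:\cM_e\to\cN$ be the restricted Yoneda embedding followed by the cobar construction. The cobar construction preserves limits, sends objectwise Kan fibrations to injective fibrations, and is weakly equivalent to the identity on objectwise Kan presheaves \cite[\S8]{Shu19}. So $y_e$ preserves the terminal object, fibrations, their pullbacks, and enriched monomorphisms. It presents the $\infty$-categorical Yoneda embedding, which is fully faithful and preserves dependent products, and $y_1\simeq y_2H$. Choose universes $V_0\subset V_1\subset\dots\subset V_\omega$ in $\cN$ so large that the images of $y_1$ and $y_2$ are $V_0$-small.

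\medskip
\textbf{Spans.} An object $X$ of the category $\cG$ consists of $X_1\in\cM_1$, $X_2\in\cM_2$, and a fibration
\[
X_R\longrightarrow yX:=y_1X_1\times y_2X_2
\]
whose two components are weak equivalences. A map $X'\to X$ is a fibration if its components in $\cM_1$ and $\cM_2$ are fibrations and so is $X'_R\to X_R\times_{yX}yX'$. We call the last map its \emph{relation}.

Without the condition on weak equivalences, this is the gluing construction of \cite{Shu15}. It has pullbacks of fibrations and dependent products, strictly preserved by the projections to $\cM_1$ and $\cM_2$. Our condition is stable under pullback of fibrations. It is also stable under dependent products: two functions are related when they send related arguments to related values, and this is an equivalence when the two given relations are, because $y_e$ preserves dependent products up to equivalence. We will use the following lifting property.
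\begin{itemize}
\item[$(\dagger)$] If $X'\to X$ is a fibration in $\cG$ and $X'_1\to X_1$ is an equivalence, then any sections of $X'_1\to X_1$ and $X'_2\to X_2$ extend to a section in $\cG$.
\end{itemize}
Indeed, by $2$-out-of-$3$ the relation is an acyclic fibration, and all objects of $\cN$ are cofibrant.

\medskip
\textbf{Universes.} Over $y_1U_i\times y_2U_i$, consider the object of functions $y_1\El\times y_2\El\to V_i$. Let $(\mathbf U_i)_R$ be the subobject of the functions that classify a span of equivalences. It is objectwise a union of components, so it is still fibrant over $y_1U_i\times y_2U_i$. By univalence of $V_i$, it is the homotopy pullback of the classifying maps $y_1U_i\to V_i\leftarrow y_2U_i$. These are homotopy monomorphisms by univalence of $U_i$, and they have the same image by the hypothesis on $H$. So $\mathbf U_i=(U_i,U_i,(\mathbf U_i)_R)$ is an object of $\cG$.

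A map to $\mathbf U_i$ amounts to a fibration in $\cG$ with codes in $U_i$ for its two components and a code in $V_i$ for its relation. To lift a type former to $\mathbf U_\omega$, compatibly with all the $\mathbf U_i$, it is therefore enough to give its relation over the generic context, in such a way that it is $V_i$-small over $\Theta^i_R$. Realignment then supplies the codes. This takes care of $\Pi$, $\Sigma$, $1$ and the codes for the $\mathbf U_i$.

\medskip
\textbf{Identity types.} Let $A\to\Theta=\mathbf U_\omega$ be the generic type in $\cG$, and let $I_e$ be the identity type of $A_e$. Reflexivity gives a map
\[
A_R\longrightarrow(A\times_\Theta A)_R\times_{y(A\times_\Theta A)}(y_1I_1\times y_2I_2).
\]
Factor it through its mapping path space $I_R$, formed over $\Theta_R$. This has the required size, and $I=(I_1,I_2,I_R)$ belongs to $\cG$ by $2$-out-of-$3$. The map $A_R\to I_R$ is an acyclic cofibration, and it remains one after pullback to the generic context of the eliminator. Lifting against it gives the third component of the eliminator, with its judgmental computation rule. By right properness, the restriction of $I_R$ to the two reflexivity paths is a path object for the relation of $A$.

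Function extensionality and univalence are inhabited propositions, so they lift to $\cG$ by $(\dagger)$.

\medskip
\textbf{Inductive types.} Consider one of $0$, $+$, $\bbN$ and the circle, with generic context of parameters $\Theta$. Let $\Delta\to\Theta$ be the fibration in $\cG$ that adds, in order: a type $B$, its point constructors, its path constructor if any, an eliminator, and \emph{propositional} computation rules. By univalence, such data are unique up to contractible choice \cite{AGS17,Soj15}. The structures of $\cM_1$ and $\cM_2$ give sections, with reflexivity as the computation paths for point constructors. By $(\dagger)$, they extend to a section in $\cG$.

We must make this section small and its point computation rules judgmental, changing only the $R$-components. The possible $R$-components of the successive items form a tower of Kan fibrations. So whenever we alter an initial segment of the data by a homotopy, the remaining data can be transported along it.

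First we alter the relation of $B$ and the point constructors. By univalence of $V_\omega$, we may replace them by any equivalent ones. The relation is equivalent to the graph of a map from $y_1B_1$ to $y_2B_2$ over $\Theta_R$. Taking the mapping path space of this graph, we may assume that the relation is a $V_0$-small object $R_0$. The point constructors make $R_0$ an algebra for an endofunctor of $\cN/\Theta_R$. This is $1+(-)$ in the case of $\bbN$, and a constant functor $C$ in the other cases. We replace $R_0$ by an algebra $R$ with an acyclic fibration $R\to R_0$, such that $R$ lifts against all algebra maps that are acyclic fibrations:
\begin{itemize}[noitemsep]
\item For $0$ and the circle, $C\to R_0$ is already a monomorphism, and we take $R=R_0$.
\item For $+$, let $R$ be the partial map classifier of $C\to R_0$ in $\cN/R_0$. Then $C\to R$ is a monomorphism, and $R$ is $V_i$-small wherever $C$ is.
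\item For $\bbN$, apply the small object argument to the free algebras on a generating set of monomorphisms. The result is $V_0$-small.
\end{itemize}
In each case the lifting property of $R$ persists after a change of base.

Now let $\Theta'$ be the generic context of the eliminator, and put $R'=\Theta'_R\times_{\Theta_R}R$. Pull back the relation of the motive along the eliminators of $\cM_1$ and $\cM_2$, obtaining a fibration $\pi:E\to R'$. Since those eliminators compute judgmentally, the induction data make $\pi$ a strict map of algebras over $\Theta'_R$. We need a section of $\pi$ that is an algebra map. We have a section $h$, and the computation paths are vertical homotopies making $h$ commute with the constructors.

Let $E^\flat$ be the object of vertical paths in $E$ that end on $h$. Then $E^\flat\to R'$ is an acyclic fibration. A map $f$ into $E$ lifts along the source map $E^\flat\to E$ precisely when it is vertically homotopic to $h\pi f$. So the computation paths allow us to lift the algebra structure of $E$ to $E^\flat$. By the choice of $R$, the algebra map $E^\flat\to R'$ has a section. It provides an algebra section $s$ of $\pi$ and a homotopy from $s$ to $h$. For the circle, this homotopy restricts at the base point to the given computation path, so the computation rule for the loop transports to $s$. We take $s$ as the $R$-component of the eliminator.

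\medskip
\textbf{Conclusion.} We have made $\cG$ a model of HoTT whose projections to $\cM_1$ and $\cM_2$ strictly preserve the structure. Interpreting the syntax in $\cG$ gives natural weak equivalences
\[
y_1\sem-_1\longleftarrow\sem-_R\longrightarrow y_2\sem-_2 .
\]
Since $y_1\simeq y_2H$ and $y_2$ is fully faithful on $\infty$-categories, we get $H\circ\sem-_1\simeq\sem-_2$.
\end{proof}

\end{document}
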